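\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\title[On the ideals and truncations of $\cW_\infty$]{On the ideals and truncations\\ of the universal $\cW_\infty$ algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B69, 17B68, 05E10}

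\begin{document}

\begin{abstract}
The universal vertex algebra $\cW(c,\lambda)$ of type $\cW(2,3,4,\ldots)$ is simple for very general values of its two parameters. It degenerates along a known family of plane curves, where it gives rise to the $Y$-algebras of Gaiotto and Rap\v{c}\'ak. We prove the conjecture that it degenerates nowhere else. More precisely, we factor its Shapovalov determinant in every weight, and we find all of its ideals at a very general point of each curve. Following the treatment of isomeric matrices by Nagpal, Sam, and Snowden, we read off the ideals from a multiplicity free decomposition and a Pieri rule. A positivity argument handles the remaining parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The principal $\cW$-algebra $\cW^k(\fsl_N)$ has one generator in each of the weights $2, \ldots, N$, and its structure constants depend rationally on $k$ and $N$. Linshaw \cite{Lin} constructed a vertex algebra $\cW(c,\lambda)$ that interpolates this family. It depends polynomially on two parameters and has one free generator in each weight $\ge 2$. Under mild hypotheses, every vertex algebra of type $\cW(2,\ldots,N)$ is a quotient of it. The classification of such algebras thus leads to the question: for which $(c,\lambda)$ does $\cW(c,\lambda)$ fail to be simple?

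An irreducible curve of such points is called a {\bf truncation curve}. Proch\'azka \cite{Pr1,Pr2} proposed a list of truncation curves, indexed by pairs of non-negative integers. These were matched in \cite{PR} with the $Y$-algebras of \cite{GR}. Creutzig and Linshaw \cite{CL} proved that the $Y$-algebras, with a Heisenberg factor removed, are indeed quotients of $\cW(c,\lambda)$. The converse, that the list is complete, has remained a conjecture. The aim of this paper is to prove it.

\subsection{Statement of results}

A point $(c,\lambda)$ with $\lambda \ne 0$ determines an unordered triple of numbers $\lambda_1,\lambda_2,\lambda_3$ by the equations
\begin{equation} \label{eq:triality}
\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3=0, \qquad
c=\prod_i(\lambda_i-1), \qquad \lambda^{-1}=\prod_i(\lambda_i-2).
\end{equation}
Let $\Sigma$ be the set of pairs of integers $r \ge s \ge 0$ other than $(0,0)$ and $(2,0)$. For $(r,s) \in \Sigma$, let $X_{r,s} \subset \bC^2$ be the closure of the set of points for which the $\lambda_i$ are non-zero and, in some order, satisfy
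\[
\frac{r}{\lambda_1}+\frac{s}{\lambda_2}=1.
\]
This is an irreducible curve; let $p_{r,s} \in \bC[c,\lambda]$ be its equation. The $X_{r,s}$ are the curves on Proch\'azka's list. For example, we can take $p_{1,0}=c$, $p_{1,1}=c+2$, and $p_{3,0}=(5c+22)\lambda-8$.

A {\bf plane partition} is a finite downward closed subset $\pi$ of $\bN^3$. Let $d_{r,s}(\pi)$ be the number of $k \ge 0$ with $(r+k,s+k,k) \in \pi$. Define integers $m_{r,s}(n)$ by
\[
\sum_{n \ge 0} m_{r,s}(n) q^n = \prod_{k \ge 1}(1-q^k) \cdot \sum_{\pi} d_{r,s}(\pi) q^{|\pi|}.
\]
The first term of this series is $q^{(r+1)(s+1)}$. Let $\Delta_n \in \bC[c,\lambda]$ be the determinant of the Shapovalov form in weight $n$ (see \S \ref{ss:linshaw}). Our first theorem settles the conjecture:

\begin{theorem} \label{mainthm1}
Up to a non-zero constant, we have
\[
\Delta_n=\prod_{(r,s) \in \Sigma} p_{r,s}^{m_{r,s}(n)}.
\]
In particular, $\cW(c,\lambda)$ is simple if and only if $(c,\lambda)$ lies on none of the curves $X_{r,s}$, and the $X_{r,s}$ are the only truncation curves.
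\end{theorem}

For instance, $\Delta_4$ is a multiple of $c^4(c+2)((5c+22)\lambda-8)$.

We say that $(c,\lambda)$ is {\bf non-resonant} if $\lambda \ne 0$, the $\lambda_i$ are non-zero, and $\lambda_1/\lambda_2 \notin \bQ$. This does not depend on the ordering, and it holds at all but countably many points of each $X_{r,s}$. Our second theorem describes every ideal at such a point:

\begin{theorem} \label{mainthm2}
Let $(c,\lambda)$ be a non-resonant point of $X_{r,s}$. Then the non-zero ideals of $\cW(c,\lambda)$ form a chain $I_0 \supsetneq I_1 \supsetneq I_2 \supsetneq \cdots$. The ideal $I_j$ is generated by one vector of weight $j(r+j)(s+j)$, and its character is
\[
\prod_{k \ge 1}(1-q^k) \cdot \sum_{d_{r,s}(\pi) \ge j} q^{|\pi|}.
\]
\end{theorem}

The proofs divide the parameter plane into two parts. At a non-resonant point, we show that the tensor product of $\cW(c,\lambda)$ with a Heisenberg algebra is multiplicity free under a commutative algebra of operators, and that its eigenlines obey a Pieri rule. This determines the ideals; see \S \ref{ss:overview}. It says nothing about curves that consist entirely of resonant points, and there are infinitely many of these. We show that each of them contains points at which $\Delta_n \ne 0$, using a positivity property of free fields.

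\subsection{Motivation}

Our approach comes from \cite{NSS}, where Nagpal, Sam, and Snowden classify the equivariant ideals in the coordinate ring of isomeric matrices, in analogy with \cite{CEP}. That ring is a multiplicity free sum indexed by strict partitions. An ideal is therefore a set of partitions, and a Pieri rule with non-zero coefficients shows that the possible sets are those closed under adding boxes. Theorem~\ref{mainthm2} is the counterpart of this statement. Here boxes can be removed as well as added, and the removal coefficient vanishes only when the box lies on one particular diagonal.

The combinatorics that we use is not new. Modules with a basis of plane partitions, including the degenerations in which one box is forbidden, were constructed by Feigin, Jimbo, Miwa, and Mukhin \cite{FJMM} for quantum toroidal $\fgl_1$. Proch\'azka \cite{Pr2} explained that the Yangian versions of these modules should describe the vacuum module of $\cW_{1+\infty}$, and obtained his list of curves from this picture. For the relation between the two algebras, see also \cite{GGLP,GRZ}. What we add is a proof that the picture holds for Linshaw's algebra at every non-resonant point, the resulting lattice of ideals and multiplicities, and the exclusion of all resonant curves. For the last step we use the familiar idea that an imaginary background charge leads to unitarity, as in \cite{CTW}.

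Apart from standard facts about vertex algebras, we rely on three published results. They are stated below as Theorems~\ref{thm:linshaw}, \ref{thm:FF}, and~\ref{thm:geom}.

\subsection{Future work}

Theorem~\ref{mainthm1} decides simplicity at every point, but we do not classify the ideals at resonant points. These include the points where two of the curves $X_{r,s}$ meet and the $\lambda_i$ are finite and non-zero. It would also be interesting to treat the even spin analog of $\cW(c,\lambda)$, for which we do not have a Pieri rule.

\subsection{Outline}

In \S \ref{s:W}, we recall $\cW(c,\lambda)$ and realize it by free fields. In \S \ref{s:class}, we classify its ideals at non-resonant points. In \S \ref{s:res}, we deal with the resonant curves. We prove Theorem~\ref{mainthm1} in \S \ref{s:det}.

\subsection{Notation}

The following symbols are used throughout:

\begin{description}[align=right,labelwidth=2.3cm,leftmargin=!]
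\item[$L$, $W$] the generators of $\cW(c,\lambda)$ of weights 2 and 3
\item[$F_N$] the Heisenberg vertex algebra on $\alpha_1,\ldots,\alpha_N$
\item[$S$] the parameter space of triples $(N,h,a)$ (see \S \ref{ss:param})
\item[$V$] the tensor product of $\cW(c,\lambda)$ with a rank one Heisenberg algebra
\item[$D$] the content operator on $V$ (see \S \ref{ss:D})
\item[$x(p)$] the content $p_1h_1+p_2h_2+p_3h_3$ of a box $p \in \bN^3$
\item[$\xi$] the distinguished content $Nh_3$
\end{description}

\section{The algebra $\cW(c,\lambda)$} \label{s:W}

\subsection{Linshaw's theorem} \label{ss:linshaw}

We work over $\bC$. We write $u_{(n)}v$ for the products in a vertex algebra and $\vac$ for its vacuum. If $u$ has weight $k$, we put $u_n=u_{(n+k-1)}$. Consider the following conditions on a vertex algebra:
\begin{itemize}
\item[(W1)] It is freely generated by a conformal vector $L$ of central charge $c$ and by fields $W^s$ of weight $s$, for $s \ge 3$.
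\item[(W2)] The field $W=W^3$ is primary, $W_{(5)}W=\frac{c}{3}\vac$, and $W^{s+1}=W_{(1)}W^s$.
\item[(W3)] There is an automorphism that fixes $L$ and negates $W$.
\end{itemize}

\begin{theorem}[\cite{Lin}] \label{thm:linshaw}
There is a vertex algebra over $\bC[c,\lambda]$ satisfying {\rm (W1)--(W3)} in which
\begin{equation} \label{eq:31}
W_{(3)}W^4=(31-16(c+2)\lambda)W,
\end{equation}
and whose specializations $\cW(c,\lambda)$ have the following properties:
\begin{enumerate}[label=\rm(\alph*)]
\item Every vertex algebra satisfying {\rm (W1)--(W3)} with $c \ne 0,-2$ is some $\cW(c,\lambda)$.
\item For $N \ge 3$ and generic $k$, the algebra $\cW^k(\fsl_N)$ is a quotient of $\cW(c,\lambda)$, where $c$ is its central charge and
\[
\lambda=\frac{N^2-1}{(N-2)(3N^2-N-2+c(N+2))}.
\]
\end{enumerate}
\end{theorem}

The ordered monomials in the generators and their derivatives form a basis, which we call the PBW basis. Twisting the invariant form of \cite{Li} by the automorphism in (W3) gives the {\bf Shapovalov form}. It is symmetric, it satisfies $(\vac,\vac)=1$, and the adjoints of $L_n$ and $W_n$ are $L_{-n}$ and $W_{-n}$. Its radical is the unique maximal proper ideal of $\cW(c,\lambda)$. We let $\Delta_n$ be its Gram determinant in the PBW basis of weight $n$. Thus $\cW(c,\lambda)$ is simple exactly when no $\Delta_n$ vanishes at $(c,\lambda)$.

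\subsection{Parameters} \label{ss:param}

Given $N,h \in \bC^{\times}$, put
\[
h_1=h, \qquad h_2=-h^{-1}, \qquad \kappa=h_1+h_2, \qquad h_3=-\kappa, \qquad \xi=Nh_3.
\]
Let $S$ be the variety of triples $(N,h,a) \in (\bC^{\times})^3$ satisfying
\[
8Na^2=(N-2)(4-\kappa^2N(N+2)).
\]
We map $S$ to the parameter plane by
\begin{equation} \label{eq:param}
c=(N-1)(1-\kappa^2N(N+1)), \qquad \lambda=\frac{1}{8Na^2}.
\end{equation}
For integral $N$, these values satisfy the relation in Theorem~\ref{thm:linshaw}(b).

Let $\epsilon_1$ and $\epsilon_3$ be the sum and the product of the $\lambda_i$. Then \eqref{eq:triality} reads $c=\epsilon_3+\epsilon_1-1$ and $\lambda^{-1}=\epsilon_3+4\epsilon_1-8$. On $S$ we have $\epsilon_1=N(1+\kappa^2)$ and $\epsilon_3=-N^3\kappa^2$. If $\kappa \ne 0$, it follows that we can take
\[
\lambda_i=\xi/h_i.
\]
Conversely, every ordered solution of \eqref{eq:triality} with non-zero entries arises in this way, with $N=\lambda_3$ and $h^2=-\lambda_2/\lambda_1$.

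A point of $S$ is non-resonant exactly when $h_1$ and $h_2$ are linearly independent over $\bQ$. At such a point the $\lambda_i$ are distinct, so the map $S \to \bC^2$ is \'etale there.

\subsection{Free fields}

Let $N \ge 3$ be an integer. Let $F_N$ be the Heisenberg vertex algebra with $[\alpha_{i,m},\alpha_{j,n}]=m\delta_{i,j}\delta_{m,-n}$. We identify it, by normal ordering, with the polynomial ring in the $\partial^k\alpha_i$. Put
\[
J=\sum_i \alpha_i, \qquad t_i=\alpha_i-J/N, \qquad \rho_i=\tfrac{N+1}{2}-i, \qquad \nu_i=\rho_i+\tfrac{N}{2},
\]
and define
\begin{align*}
L &= \frac12 \sum_i t_i^2+\kappa\sum_i \rho_i \partial t_i, \\
X &= \frac16 \sum_i t_i^3+\frac{\kappa}{4}\sum_{i<j}(t_j\partial t_i-t_i\partial t_j)+\frac{\kappa}{2}\sum_i \rho_i t_i\partial t_i+\frac{\kappa^2}{4}\sum_i \rho_i^2\partial^2t_i, \\
U &= \frac16 \sum_i \alpha_i^3+\frac{\kappa}{4}\sum_{i<j}(\alpha_j\partial \alpha_i-\alpha_i\partial \alpha_j)+\frac{\kappa}{2}\sum_i \nu_i \alpha_i\partial \alpha_i+\frac{\kappa^2}{4}\sum_i \nu_i^2\partial^2\alpha_i.
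\end{align*}
The Virasoro field $L$ has the central charge $c$ of \eqref{eq:param}. Substituting $\alpha_i=t_i+J/N$ gives
\begin{equation} \label{eq:UX}
U=X+\frac{JL}{N}+\frac{J^3}{6N^2}+\frac{\kappa N}{4}\partial L+\frac{\kappa}{4}J\partial J+(\text{constant}) \cdot \partial^2J.
\end{equation}

For $1 \le i<N$, put $T_i=\frac14(\alpha_i-\alpha_{i+1})^2+\frac{\kappa}{2}\partial(\alpha_i-\alpha_{i+1})$. Let $F^{(i)} \subset F_N$ be the subalgebra generated by $T_i$, by $\alpha_i+\alpha_{i+1}$, and by the $\alpha_j$ with $j \ne i,i+1$. The following is due to Feigin and Frenkel; see \cite[\S 15.4]{FB} and \cite[Chapter~19]{MO}.

\begin{theorem} \label{thm:FF}
For very general $\kappa$, the commutant of $J$ in $\bigcap_i F^{(i)}$ is $\cW^k(\fsl_N)$, with conformal vector $L$. Here $\kappa^2=(k+N-1)^2/(k+N)$.
\end{theorem}

\begin{proposition} \label{prop:miura}
Let $(N,h,a) \in S$, with $N \ge 3$ an integer. There is a homomorphism $\cW(c,\lambda) \to F_N$ with $L \mapsto L$ and $W \mapsto X/a$. It is injective in weights $\le N$.
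\end{proposition}

\begin{proof}
First suppose that $\kappa$ is very general. Expanding in $\alpha_i \pm \alpha_{i+1}$, we find that
\[
U-\tfrac12(\alpha_i+\alpha_{i+1})T_i-\tfrac{\kappa}{2}(N-i)\partial T_i
\]
does not involve $\alpha_i-\alpha_{i+1}$ or its derivatives. Thus $U \in F^{(i)}$ for all $i$, and so $X \in \cW^k(\fsl_N)$ by \eqref{eq:UX}. The involution $t_i \mapsto -t_{N+1-i}$ fixes $L$ and negates $X$. For $n>0$ the vector $L_nX$ lies in the span of $\vac$ and $L$, so it vanishes. Hence $X$ is primary.

By Wick's theorem, the cubic, quadratic, and linear parts of $X$ contribute respectively
\[
\frac{(N-1)(N-2)}{6N}, \qquad -\frac{\kappa^2(N-1)(N-2)(5N+6)}{24}, \qquad \frac{\kappa^4N(N^2-1)(N^2-4)}{24}
\]
to $X_{(5)}X$. The sum is $a^2c/3$. Theorem~\ref{thm:linshaw}(b) and (W3) now give the homomorphism. Its existence amounts to operator product identities that depend regularly on $(h,a)$, so it exists for all $(h,a)$.

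For injectivity, filter $F_N$ by polynomial degree and put $q_s=\sum_i t_i^s$. The image of $W^s$ has degree $\le s$, and its component $g_s$ of degree $s$ involves no derivatives. Only single contractions contribute to the top component of $W_{(1)}W^s$. Thus $g_{s+1}$ is obtained from $g_s$ by a derivation that takes $q_j$ to a non-zero multiple of $q_{j+1}-q_2q_{j-1}/N$. By induction, $g_s$ is a non-zero multiple of $q_s$ plus a polynomial in $q_2,\ldots,q_{s-1}$.

It follows that $q_2,g_3,\ldots,g_N$ are algebraically independent. By the Jacobian criterion, they remain so together with all their derivatives. The PBW monomials of weight $\le N$ therefore have linearly independent top components.
\end{proof}

\section{Classification of ideals} \label{s:class}

\subsection{Overview} \label{ss:overview}

For a point of $S$, let $H$ be the Heisenberg vertex algebra with $[J_m,J_n]=Nm\delta_{m,-n}$, and put $V=\cW(c,\lambda) \otimes H$. The ideals of $V$ are the spaces $I \otimes H$, with $I$ an ideal of $\cW(c,\lambda)$. We extend the Shapovalov form to $V$ by making $J_{-n}$ adjoint to $J_n$. The character of $V$ is $\prod_k (1-q^k)^{-k}$, so by MacMahon's formula $\dim V_n$ is the number of plane partitions of size $n$. We proceed as follows.
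\begin{itemize}
\item We define an operator $D$ on $V$, and show that the ideals are the subspaces stable under $D$ and $J_{\pm 1}$.
\item For integral $N$, these three operators satisfy known relations. We extend the relations to all $N$ by Zariski density.
\item The relations produce one eigenvector for each plane partition. Counting dimensions shows that these form a basis.
\item In this basis $J_{-1}$ adds a box and $J_1$ removes one. We determine which coefficients vanish, and this gives the ideals.
\end{itemize}

\subsection{The content operator} \label{ss:D}

Define a weight preserving operator on $V$ by
\[
D=aW_0+\frac1N\sum_{n \ne 0}J_{-n}L_n+\frac{(J^3)_0}{6N^2}+\frac{\kappa}{2}\sum_{n>0}(n-1)J_{-n}J_n-\frac{\kappa N}{2}L_0.
\]
Here $L$ is the conformal vector of the factor $\cW(c,\lambda)$. The operator $D$ is self-adjoint, and it kills $\vac$ and $J_{-1}\vac$.

\begin{proposition} \label{prop:stable}
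A subspace of $V$ is an ideal if and only if it is stable under $D$, $J_1$, and $J_{-1}$.
\end{proposition}

\begin{proof}
An ideal is clearly stable. Conversely, consider a stable subspace. With $T=L+J^2/(2N)$, we have
\[
[D,J_n]=-nT_n-\tfrac{\kappa N}{2}\,n(|n|-1)J_n.
\]
Thus the subspace is stable under $T_{\pm 1}$. Since $[T_{\pm1},J_n]=-nJ_{n \pm 1}$, it is stable under every $J_n$, and hence under $T_n$ and $L_n$ for $n \ne 0$. It is then stable under $L_0=\frac12[L_1,L_{-1}]$, and under $W_0$ because $a \ne 0$. Finally, $[L_n,W_0]=2nW_n$. As $J$, $L$, and $W$ generate $V$, the subspace is a submodule, and thus an ideal.
\end{proof}

\subsection{The exchange relations}

Put
\[
P_{\pm}(u)=\prod_{i=1}^3(u \pm h_i), \qquad \varphi(u)=P_+(u)/P_-(u).
\]
Write $\delta=\ad D$, and define
\[
e_j=\delta^j(J_{-1}), \qquad f_j=(-\delta)^j(J_1), \qquad \psi_j=[f_0,e_j], \qquad
\psi(u)=1+\kappa\sum_{j \ge 0}\psi_ju^{-j-1}.
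\]
For an integer $N$ and $b \in \bC^N$, we make the same definitions on $F_N$, with $D$ replaced by
\[
D_b=\sum_i\Big(\frac{(\alpha_i^3)_0}{6}+\sum_{n>0}\big(b_i+\tfrac{\kappa}{2}(n-1)\big)\alpha_{i,-n}\alpha_{i,n}\Big)+\kappa\sum_{i<j}\sum_{n>0}n\,\alpha_{i,-n}\alpha_{j,n}.
\]

\begin{theorem}[\cite{MO,SV,Ts}] \label{thm:geom}
For very general $h$ and $b$, the space $F_N$ has a basis indexed by $N$-tuples of partitions with the following properties. Give the box $(k,l) \in \bN^2$ of the $i$th partition the content $b_i+kh_1+lh_2$. Then $D_b$ is diagonal and acts by the sum of the contents, $J_{-1}$ adds a box, and $J_1$ removes a box. Moreover, $[f_j,e_i]=\psi_{i+j}$, and $\psi(u)$ is diagonal with eigenvalue
\[
\prod_{i=1}^N\frac{u-b_i+\kappa}{u-b_i} \cdot \prod_x \varphi(u-x),
\]
where $x$ runs over the contents of the boxes.
\end{theorem}

The basis is the fixed point basis in the equivariant cohomology of the moduli spaces of framed rank $N$ sheaves on the plane. The identification of this cohomology with $F_N$, under which $D_b$ is multiplication by the tautological divisor, is in \cite[Chapters~12--14]{MO}. The commutators are computed in \cite[\S 3]{SV} and \cite[\S 3]{Ts}. We have normalized the parameters by $h_1h_2=-1$.

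\begin{proposition} \label{prop:rel}
At every point of $S$, the following hold on $V$:
\begin{enumerate}[label=\rm(\alph*)]
\item We have $[f_j,e_i]=\psi_{i+j}$. The $\psi_j$ are self-adjoint, and commute with each other and with $D$.
\item We have $\psi(u) \cdot P_-(u-\delta)(e_0)=P_+(u-\delta)(e_0) \cdot \psi(u)$.
\item We have $\psi(u)\vac=\frac{u-\xi}{u}\vac$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (c) holds because $\psi_0=N$ and $e_j\vac=0$ for $j>0$. Since $f_j$ is adjoint to $e_j$, self-adjointness of $\psi_j$ follows from the first identity in (a).

By Theorem~\ref{thm:geom}, the remaining identities hold on $F_N$ for very general $h$ and $b$, and hence for all $h$ and $b$. Take $b_i=-\kappa(N-i)$. For $i \ne j$ we have
\begin{gather*}
(\alpha_j\partial\alpha_i-\alpha_i\partial\alpha_j)_0=2\sum_{n>0}n(\alpha_{i,-n}\alpha_{j,n}-\alpha_{j,-n}\alpha_{i,n}), \\
(\alpha_i\partial\alpha_i)_0=-2\sum_{n>0}\alpha_{i,-n}\alpha_{i,n}.
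\end{gather*}
Therefore $D_b=U_0+\frac{\kappa}{2}\sum_{n>0}nJ_{-n}J_n$. Taking zero modes in \eqref{eq:UX}, we see that the map $V \to F_N$ supplied by Proposition~\ref{prop:miura} intertwines $D$ with $D_b$. This map is injective in weights $\le N$.

Now fix $n$. On $V_n$, each identity is an equality between matrices of regular functions on $S$, and it involves only weights $\le n+2$. We have shown that it holds whenever $N$ is an integer $\ge n+3$. Such points are Zariski dense in $S$.
\end{proof}

\subsection{Plane partitions}

For the rest of this section we consider only non-resonant points. In particular, $\kappa \ne 0$. Let $\Lambda=\bZ h_1+\bZ h_2 \cong \bZ^2$. The {\bf content} of a box $p \in \bN^3$ is $x(p)=\sum_i p_ih_i \in \Lambda$. Two boxes have the same content exactly when they differ by a multiple of $(1,1,1)$.

For a plane partition $\pi$, let $m_{\pi}(x)$ be the number of its boxes of content $x$. This function determines $\pi$, and $m_{\pi} \le m_{\pi'}$ implies $\pi \subset \pi'$. Put
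\[
x(\pi)=\sum_{p \in \pi}x(p), \qquad
\chi_{\pi}(u)=\frac1u\prod_{p \in \pi}\varphi(u-x(p)), \qquad
\psi_{\pi}(u)=(u-\xi)\chi_{\pi}(u).
\]

\begin{lemma} \label{lem:comb}
Let $\pi$ and $\pi'$ be plane partitions.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\psi_{\pi}=\psi_{\pi'}$ then $\pi=\pi'$. If $\psi_{\pi'}(u)=\varphi(u-x)\psi_{\pi}(u)$ with $x \in \Lambda$, then $\pi'$ is obtained from $\pi$ by adding a box of content $x$.
\item The content of an addable box of $\pi$ differs from that of every other addable or removable box.
\item If $p$ is addable then $\chi_{\pi}$ has a simple pole at $x(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Regard divisors supported on $\Lambda$ as elements of the group ring $\bZ[\Lambda]$, which is a domain. The divisor of $u\chi_{\pi}$ is the product of $m_{\pi}$ with the non-zero divisor of $\varphi$. The hypotheses thus say that $m_{\pi'}-m_{\pi}$ is zero, or is the indicator function of $x$.

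(b) Two addable boxes are incomparable. If $p$ is addable and $p'=p-k(1,1,1)$ is a box with $k \ge 1$, then $p'<p-(1,0,0) \in \pi$. Hence $p'$ is not removable.

(c) Let $\varepsilon_i$ be the standard basis of $\bZ^3$, and put $x=x(p)$. The set $\pi$ contains every box strictly below $p$ and no box $\ge p$. Therefore
\[
m_{\pi}(x+h_i)=\min(p+\varepsilon_i), \qquad m_{\pi}(x-h_i)=\min(p-\varepsilon_i)+1,
\]
where $\min$ denotes the least coordinate. The order of $u\chi_{\pi}$ at $x$ is thus
\[
\sum_i\big(\min(p+\varepsilon_i)-\min(p-\varepsilon_i)\big)-3.
\]
This is $-1$ unless the coordinates of $p$ are all equal, in which case it is $0$. The exceptional case is exactly the case $x=0$, where the factor $1/u$ supplies the pole.
\end{proof}

\subsection{The Pieri rule}

Put $e(u)=\sum_j e_ju^{-j-1}$. Suppose that $v$ satisfies
\begin{equation} \label{eq:eigen}
Dv=x(\pi)v, \qquad \psi(u)v=\psi_{\pi}(u)v.
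\end{equation}
Then $e(u)v=(u-D+x(\pi))^{-1}e_0v$ is a rational function of $u$, and
\begin{equation} \label{eq:comm}
f_0e(u)v-e(u)f_0v=\kappa^{-1}(\psi_{\pi}(u)-1)v.
\end{equation}
Furthermore, suppose that $w$ is obtained by applying a polynomial in $D$ to $e_0v$, and that $Dw=(x(\pi)+x)w$. Then Proposition~\ref{prop:rel}(a,b) gives
\begin{equation} \label{eq:shift}
\psi(u)w=\varphi(u-x)\psi_{\pi}(u)w.
\end{equation}

\begin{proposition} \label{prop:multfree}
Suppose $\xi \notin \Lambda$. Then $V_n$ has a basis $\{v_{\pi}\}$, indexed by the plane partitions of size $n$, in which $v_{\pi}$ satisfies \eqref{eq:eigen}. The vector $J_{-1}v_{\pi}$ is a combination of those $v_{\pi'}$ with $\pi \subset \pi'$.
\end{proposition}

\begin{proof}
Once the bases in two consecutive weights are known, the second assertion follows for those weights from \eqref{eq:shift} and Lemma~\ref{lem:comb}(a). We construct the bases by induction, starting with $v_{\varnothing}=\vac$.

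Assume they exist in weights $\le n$. Let $\pi$ have size $n$, and let $p$ be an addable box of $\pi$. Consider the coefficient of $v_{\pi}$ in \eqref{eq:comm}, with $v=v_{\pi}$. The right side has a pole at $x(p)$, by Lemma~\ref{lem:comb}(c) and the assumption on $\xi$. By the second assertion in weights $n-1$ and $n$, the term $e(u)f_0v_{\pi}$ contributes poles only at contents of removable boxes of $\pi$. By Lemma~\ref{lem:comb}(b), it follows that $e(u)v_{\pi}$ has a pole at $x(p)$.

Some polynomial in $D$ therefore takes $e_0v_{\pi}$ to a non-zero eigenvector with eigenvalue $x(\pi)+x(p)$. By \eqref{eq:shift}, this vector satisfies \eqref{eq:eigen} for $\pi \cup \{p\}$. We have now found an eigenvector for every plane partition of size $n+1$. They have distinct eigenvalues by Lemma~\ref{lem:comb}(a), and their number is $\dim V_{n+1}$. Thus they form a basis.
\end{proof}

We now remove the assumption on $\xi$. Fix a non-resonant point $(N_0,h,a) \in S$. Keep $h$ fixed and let $N$ vary near $N_0$, with $a$ varying holomorphically. Let $\cO$ be the discrete valuation ring of germs of holomorphic functions at $N_0$, and let $V_{\cO}$ be the resulting vertex algebra over $\cO$. We write $\pi \lessdot \pi'$ if $\pi'$ is obtained from $\pi$ by adding one box.

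\begin{proposition} \label{prop:pieri}
The $\cO$-module $V_{\cO}$ has an orthogonal basis $\{v_{\pi}\}$ satisfying \eqref{eq:eigen}. We have
\[
J_{-1}v_{\pi}=\sum_{\pi \lessdot \pi'}A(\pi,\pi')v_{\pi'}, \qquad
J_1v_{\pi'}=\sum_{\pi \lessdot \pi'}B(\pi,\pi')v_{\pi}.
\]
Put $n_{\pi}=(v_{\pi},v_{\pi})$. Then $n_{\pi} \ne 0$, and for $\pi'=\pi \cup \{p\}$ we have
\begin{equation} \label{eq:AB}
A(\pi,\pi')B(\pi,\pi') \in \bC^{\times} \cdot (x(p)-\xi), \qquad
A(\pi,\pi')n_{\pi'}=B(\pi,\pi')n_{\pi}.
\end{equation}
\end{proposition}

\begin{proof}
Fix a weight $n$. By Lemma~\ref{lem:comb}(a), some finite linear combination $\Psi$ of the $\psi_j$ is assigned distinct values at $N_0$ by the functions $\psi_{\pi}$ with $|\pi|=n$. Proposition~\ref{prop:multfree} applies for all but countably many $N$, so by continuity it determines the characteristic polynomial of $\Psi$. Thus $\Psi$ has simple spectrum at $N_0$, and has a basis of eigenvectors over $\cO$. Again by continuity, these satisfy \eqref{eq:eigen} and the formula for $J_{-1}$. They are orthogonal because $\Psi$ is self-adjoint.

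For arbitrary $\pi$ and $\pi'$, let $A(\pi,\pi')$ and $B(\pi,\pi')$ denote the matrix entries of $J_{-1}$ and $J_1$. The second identity in \eqref{eq:AB} holds for all pairs, by adjointness. For the first, take the residue at $x(p)$ of the coefficient of $v_{\pi}$ in \eqref{eq:comm}. By Lemma~\ref{lem:comb}(b), the left side gives $A(\pi,\pi')B(\pi,\pi')$. By Lemma~\ref{lem:comb}(c), the right side gives a non-zero constant times $x(p)-\xi$.

Since $\xi=Nh_3$ is not constant, this product is a non-zero element of $\cO$. By induction on $|\pi|$, every $n_{\pi}$ is non-zero. The second identity now shows that $B(\pi,\pi')=0$ unless $\pi \lessdot \pi'$.
\end{proof}

\subsection{Application to ideals}

Put $\xi_0=N_0h_3$. Call a box {\bf critical} if its content is $\xi_0$, and let $d(\pi)$ be the number of critical boxes in $\pi$. Since $h_i=\xi_0/\lambda_i$, a box $p$ is critical exactly when $\sum_i p_i/\lambda_i=1$.

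If there are critical boxes, they are the boxes $p^0+k(1,1,1)$ with $k \ge 0$, for a unique $p^0$ with a zero coordinate. This $p^0$ is a permutation of $(r,s,0)$ for a unique $(r,s) \in \Sigma$; the pair $(2,0)$ cannot occur because no $\lambda_i$ equals 2. Thus a non-resonant point lies on at most one curve $X_{r,s}$, and lies on one exactly when critical boxes exist. In that case $d=d_{r,s}$, up to a permutation of the three coordinates.

\begin{theorem} \label{thm:ideals}
We have $\ord n_{\pi}=d(\pi)$ for all $\pi$. At $N=N_0$, the non-zero ideals of $V$ are exactly the non-zero spaces among
\[
V^{\ge j}=\operatorname{span}\{v_{\pi} \mid d(\pi) \ge j\}, \qquad j \ge 0.
\]
\end{theorem}

\begin{proof}
An ideal is graded and stable under the $\psi_j$, so it is spanned by some of the $v_{\pi}$. By Proposition~\ref{prop:stable}, the ideals therefore correspond to the sets of plane partitions that are closed under those Pieri moves whose coefficient is non-zero at $N_0$.

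For a move that involves a non-critical box, both $A$ and $B$ are units, by \eqref{eq:AB}. Let $C_j$ be the set of $\pi$ with $d(\pi)=j$. If it is non-empty then it has a least element $\beta_j$. This is the empty set for $j=0$, and the set of boxes $\le p^0+(j-1)(1,1,1)$ for $j \ge 1$. Every $\pi \in C_j$ is reached from $\beta_j$ by adding non-critical boxes. Hence an ideal contains all or none of the $v_{\pi}$ with $\pi \in C_j$, and $\ord n_{\pi}$ takes a single value $o_j$ on $C_j$. We have $o_0=0$. This finishes the proof if there are no critical boxes.

Otherwise, consider a move from $C_{j-1}$ to $C_j$. By \eqref{eq:AB},
\[
\ord A+\ord B=1, \qquad \ord B-\ord A=o_j-o_{j-1}.
\]
The pair $(\ord A,\ord B)$ is therefore the same for all such moves, and is either $(0,1)$ or $(1,0)$. In the second case the $v_{\pi}$ with $d(\pi)<j$ would span a proper ideal containing $\vac$, which is impossible. So $o_j=o_{j-1}+1$. Moreover, at $N_0$ every move that adds a critical box has non-zero coefficient, and every move that removes one has coefficient zero. The description of the ideals follows.
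\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Write $V^{\ge j}=I_j \otimes H$. The chain and the characters are given by Theorem~\ref{thm:ideals}. The lowest weight space of $V^{\ge j}$ is spanned by $v_{\beta_j}$, so this vector lies in $I_j \otimes \vac$. Its weight is $|\beta_j|=j(r+j)(s+j)$. It is not in $V^{\ge j+1}$, so it generates $I_j$.
\end{proof}

\section{Resonant curves} \label{s:res}

\subsection{Statement of results}

We now turn to the curves about which \S \ref{s:class} gives no information. The following two statements will suffice to rule them all out.

\begin{theorem} \label{thm:res}
Let $n \ge 0$.
\begin{enumerate}[label=\rm(\alph*)]
\item Let $(N,h,a) \in S$, where $N \ge \max(n,3)$ is an integer and $\kappa$ is zero or purely imaginary. Then $\Delta_n(c,\lambda) \ne 0$.
\item If $r \ge \max(n,1)$ is an integer then $\Delta_n(2r,0) \ne 0$.
\end{enumerate}
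\end{theorem}

\subsection{Positivity}

Let $\theta$ be the conjugate linear automorphism of the polynomial ring $F_N$ given by $\theta(\partial^k\alpha_i)=(-1)^k\partial^k\alpha_i$. Wick's theorem shows that
\[
\theta(u_{(m)}v)=(-1)^{m+1}(\theta u)_{(m)}(\theta v).
\]
A vertex subalgebra generated by $\theta$-fixed vectors is therefore $\theta$-stable.

\begin{lemma} \label{lem:pos}
Let $g \colon \cW(c,\lambda) \to F_N$ be a weight preserving homomorphism with $\theta$-stable image. If $g$ is injective in weight $n$ then $\Delta_n(c,\lambda) \ne 0$.
\end{lemma}

\begin{proof}
The contraction of $\theta(\partial^k\alpha_i)$ at $z$ with $\partial^l\alpha_j$ at $0$ is $\delta_{i,j}(k+l+1)!\,z^{-k-l-2}$. The matrix with entries $(k+l+1)!=\int_0^{\infty}t^{k+l+1}e^{-t}\,dt$ is positive definite. It thus defines a positive definite Hermitian form on the span of the $\partial^k\alpha_i$, and hence on its symmetric algebra $F_N$. By Wick's theorem, if $u$ has weight $n$ then $(\theta u)_{(2n-1)}u$ is $\vac$ times the squared norm of $u$.

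Suppose that $v \ne 0$ has weight $n$ and lies in the radical of the Shapovalov form. Choose $v'$ of weight $n$ with $g(v')=\theta g(v)$. Since $g(v) \ne 0$, the vector $v'_{(2n-1)}v$ is a non-zero multiple of $\vac$. This is impossible, as the radical is a proper ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}(a)]
Each factor of $\kappa$ in $L$ and $X$ comes with exactly one derivative, and the remaining coefficients are real. Thus $\theta$ fixes $L$ and $X$. Apply Lemma~\ref{lem:pos} to the homomorphism of Proposition~\ref{prop:miura}.
\end{proof}

\subsection{The line $\lambda=0$}

This line does not meet the image of $S$. We use the realization of the linear $\cW_{\infty}$ algebra by complex bosons \cite{BK,PRS}. In $F_{2r}$, put
\[
\beta_i=\frac{\alpha_i+\sqrt{-1}\,\alpha_{r+i}}{\sqrt2}, \qquad
\gamma_i=\frac{\alpha_i-\sqrt{-1}\,\alpha_{r+i}}{\sqrt2}, \qquad
\omega_{k,l}=\sum_{i=1}^r \partial^k\beta_i\,\partial^l\gamma_i.
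\]
The $\omega_{k,l}$ and $\vac$ span a Lie conformal algebra. Let $E$ be its universal enveloping vertex algebra, with the central element identified with the vacuum.

\begin{lemma} \label{lem:linear}
We have $E \cong \cW(2r,0)$.
\end{lemma}

\begin{proof}
The conformal vector $L=\omega_{0,0}$ has central charge $2r$. Put $Y=\omega_{1,0}-\omega_{0,1}$. Exchanging $\beta$ and $\gamma$ fixes $L$ and negates $Y$. This gives (W3), and shows as in Proposition~\ref{prop:miura} that $Y$ is primary. Wick's theorem gives $Y_{(5)}Y=4r\vac$, so we take $W=Y/\sqrt6$. It also gives
\[
Y_{(1)}\partial^k\beta_i=(2k+3)\partial^{k+1}\beta_i, \qquad
Y_{(3)}\partial\beta_i=6\beta_i, \qquad Y_{(3)}\partial^2\beta_i=30\,\partial\beta_i,
\]
and the same formulas, with opposite signs, for $\gamma_i$.

Identify $\omega_{k,l}$ with the monomial $y^kz^l$, so that $\partial$ is multiplication by $y+z$. Then
\[
Y_{(1)}(y^kz^l)=(2k+3)y^{k+1}z^l-(2l+3)y^kz^{l+1}.
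\]
Modulo $y+z$, this is multiplication by $(2k+2l+6)y$. Hence no $W^s=W_{(1)}^{s-3}W$ is a total derivative. The derivatives of $L$ and of the $W^s$ therefore form a basis for the span of the $\omega_{k,l}$. This proves (W1) and (W2), and so $E \cong \cW(2r,\lambda)$ for some $\lambda$, by Theorem~\ref{thm:linshaw}(a). Finally,
\[
Y_{(1)}Y=5y^2-6yz+5z^2, \qquad Y_{(3)}Y_{(1)}Y=186(y-z).
\]
Thus $W_{(3)}W^4=31W$, and $\lambda=0$ by \eqref{eq:31}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}(b)]
The image of $E \to F_{2r}$ is generated by $L$ and $Y$, which are fixed by $\theta$. The polynomials $\omega_{k,l}$ with $k,l<r$ are the entries of a product of two generic $r \times r$ matrices, and so are algebraically independent. Comparing top degree components, we see that $E \to F_{2r}$ is injective in weights $\le r$. Now apply Lemmas~\ref{lem:pos} and~\ref{lem:linear}.
\end{proof}

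\section{Proof of the determinant formula} \label{s:det}

The polynomial $\Delta_n$ is non-zero by Theorem~\ref{thm:res}. We first find its irreducible factors, and then their multiplicities.

\begin{lemma} \label{lem:components}
Every irreducible component $C$ of the locus $\Delta_n=0$ is one of the curves $X_{r,s}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:res}(b), the curve $C$ is not the line $\lambda=0$. Nor is it the curve $\epsilon_3=0$, since that contains the points of Theorem~\ref{thm:res}(a) with $\kappa=0$. Thus a dense subset of $C$ is the image of an irreducible curve $\widetilde{C}$ of ordered triples $(\lambda_1,\lambda_2,\lambda_3)$ with non-zero entries.

Suppose that $\lambda_1/\lambda_2$ is a rational constant on $\widetilde{C}$. Then $\widetilde{C}$ is dense in a line through the origin, spanned by a triple of non-zero rational numbers. Two of these numbers have the same sign, and after reordering we may assume that they are the first two. Then $h^2=-\lambda_2/\lambda_1$ is a negative constant, so $\kappa$ is purely imaginary. The coordinate $N=\lambda_3$ takes all but finitely many values on $\widetilde{C}$, and in particular takes arbitrarily large integer values. This contradicts Theorem~\ref{thm:res}(a).

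It follows that all but countably many points of $C$ are non-resonant. The algebra $\cW(c,\lambda)$ is not simple at these points, so by Theorem~\ref{thm:ideals} each of them lies on some $X_{r,s}$. Since $\Sigma$ is countable, one curve $X_{r,s}$ contains infinitely many points of $C$, and hence equals $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
By Lemma~\ref{lem:components}, the polynomial $\Delta_n$ is a non-zero constant times a product of powers of the $p_{r,s}$. Fix $(r,s) \in \Sigma$, and let $\mu_n$ be the exponent of $p_{r,s}$ in $\Delta_n$.

The equation $r/\lambda_1+s/\lambda_2=1$ is not homogeneous, so $\lambda_1/\lambda_2$ is not constant on its solutions. We can therefore choose a non-resonant point $(N_0,h,a) \in S$ lying over $X_{r,s}$. Its image lies on no other curve in our list. The map $S \to \bC^2$ is \'etale at this point, and the inverse image of $X_{r,s}$ is locally the smooth curve $Nh_3=x(p^0)$. Thus, with $h$ fixed, $p_{r,s}$ vanishes to order one at $N_0$, and $\Delta_n$ vanishes to order $\mu_n$.

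We now compute the order of the Gram determinant of $V_{\cO}$ in weight $n$ in two ways. By Theorem~\ref{thm:ideals}, it is $\sum_{|\pi|=n}d_{r,s}(\pi)$. On the other hand, $V_n$ is the orthogonal sum of the spaces $\cW(c,\lambda)_{n-k} \otimes H_k$, and the form on $H_k$ is non-degenerate. The order is therefore $\sum_k \mu_{n-k}\dim H_k$. We conclude that
\[
\sum_n \mu_nq^n \cdot \prod_{k \ge 1}(1-q^k)^{-1}=\sum_{\pi}d_{r,s}(\pi)q^{|\pi|},
\]
and so $\mu_n=m_{r,s}(n)$.

Since $m_{r,s}(n)=1$ for $n=(r+1)(s+1)$, every $p_{r,s}$ divides some $\Delta_n$. Hence the points at which $\cW(c,\lambda)$ is not simple are exactly the points of $\bigcup_{(r,s) \in \Sigma}X_{r,s}$. An irreducible curve contained in this countable union is one of the $X_{r,s}$, which completes the proof.
\end{proof}

\end{document}
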